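\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gr}{Gr}

\newtheorem{theorem}{Theorem}[section]
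\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}

\begin{document}
\title[Rao's theorem in every codimension]{Complete intersection liaison and Rao's theorem in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two subschemes of projective space are {\em evenly linked} if one can pass from the first to the second by an even number of complete intersection links. In codimension two, Gaeta identified the class of a complete intersection, and Rao classified all even liaison classes by stable equivalence classes of vector bundles. We ask what replaces these two theorems in higher codimension, and we give an answer in characteristic zero.

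We show that the generators of an unmixed ideal of any height, together with the generators of its canonical module, extend to a linear map on a highest weight module of a Kac--Moody algebra. This map satisfies a fixed system of quadratic equations, and it is unique up to the symmetries of a flag variety. We call it a {\em Rao vector}. In codimension two it is the Pl\"ucker vector of Rao's bundle.

Our main result is that two subschemes of any codimension are evenly linked if and only if their Rao vectors are stably equivalent. No Cohen--Macaulay hypothesis is needed, and the theorem also holds in Gorenstein local rings. In particular, a subscheme is in the class of a complete intersection exactly when some coordinate of its Rao vector is a non-zero constant.
\end{abstract}

\maketitle

\section{Introduction}

Liaison began as a tool for classifying space curves, and it took its modern form in the work of Peskine and Szpiro \cite{PS}. Accounts of the theory can be found in \cite{Mig} and \cite{MN1}. All links in this paper are by complete intersections.

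Two theorems govern the subject in codimension two. Gaeta \cite{Gaeta} proved that the subschemes in the linkage class of a complete intersection, the {\em licci} subschemes, are the arithmetically Cohen--Macaulay ones. Rao \cite{Rao1,Rao2} proved that the even liaison classes of locally Cohen--Macaulay subschemes correspond to stable equivalence classes of certain vector bundles. His theorem was extended to all unmixed subschemes in \cite{Nollet,Nagel,Har}.

This leaves two natural questions in codimension at least three. First, which subschemes are licci? Second, when are two subschemes evenly linked? Both are long-standing; see \cite{MN1,MN2} and, more recently, \cite{Som}. Many necessary conditions are known. They come from intermediate cohomology, from Koszul homology \cite{Hun}, from the shifts in a free resolution \cite{HU}, and from the twisted conormal module \cite{KMMNP}. One might hope to settle both questions by linking down with complete intersections of least degree, as Gaeta did. Huneke, Migliore, Nagel and Ulrich \cite{HMNU} showed that this fails for licci subschemes, and Migliore and Nagel \cite{MN2} showed that in other classes it fails already in codimension two.

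We follow Rao instead, and construct a complete invariant. Let $c\ge2$ be the codimension. For $d,t\ge 1$ consider the graph
\begin{equation}\label{graph}
\begin{array}{ccccccccccc}
x_1&-&\cdots&-&x_{c-1}&-&y_1&-&\cdots&-&y_d\\
&&&&|\\
&&&&z_1&-&z_2&-&\cdots&-&z_t.
\end{array}
\end{equation}
Let $V$ be the fundamental representation of the associated Kac--Moody algebra that belongs to the node $x_1$. It contains distinguished vectors $e_1,\dots,e_c$, $a_1,\dots,a_d$, $b_1,\dots,b_t$. Its symmetric square contains a highest weight vector of the form
\[
a_1b_1+e_1m_1+\dots+e_cm_c,\qquad m_i\in V,
\]
which generates a module $Q$ of quadrics. A {\em Rao vector} over a ring $R$ is a linear map $w\colon V\to R$ on which these quadrics vanish. Our first result is a structure theorem.

\begin{theorem}\label{intro-structure}
Let $R$ be a Cohen--Macaulay ring containing a field of characteristic zero. Let $f_1,\dots,f_c$ be a regular sequence, and let $h_1,\dots,h_d,h'_1,\dots,h'_t$ be elements such that all products $h_ih'_j$ lie in $(f_1,\dots,f_c)$. Then there is a Rao vector $w$ with
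\[
w(e_l)=f_l,\qquad w(a_i)=h_i,\qquad w(b_j)=h'_j,
\]
and it is unique up to a symmetry in the sense of Definition \ref{def-sym}.
\end{theorem}

When $I=(f,h)$ and $I'=(f,h')$ are linked by $(f)$, we obtain in this way a Rao vector that {\em presents} $I$. Two Rao vectors are {\em equivalent} if they differ by an automorphism of $V\otimes R$ that preserves the quadrics and the Kac--Moody flag variety. They are {\em stably equivalent} if this holds after we increase $d$ and $t$ and fill the new coordinates with zeros. Precise definitions are in Section \ref{background}. Our main result is the following.

\begin{theorem}\label{intro-main}
Work over an algebraically closed field of characteristic zero, and let $X,Y\subset\PP^n$ be unmixed subschemes of any codimension $c\ge2$. Then $X$ and $Y$ are evenly linked if and only if the Rao vectors presenting their ideals are stably equivalent. The same holds for unmixed ideals in a Gorenstein local ring containing $\mathbb Q$.
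\end{theorem}

The proof also describes the whole class of $X$. Its members are obtained by evaluating the single vector $w$, padded with zeros, at the points of the flag variety (Theorem \ref{main}). In the other direction, every Rao vector that vanishes only in codimension greater than $c$ determines an even liaison class. This gives a bijective correspondence for generically licci subschemes, which include all reduced ones (Theorem \ref{bijection}). The first question is answered as follows.

\begin{corollary}\label{intro-licci}
The coordinates of a Rao vector presenting $I_X$ define the non-licci locus of $X$. The subscheme $X$ is licci if and only if one of them is a non-zero constant.
\end{corollary}

The closest earlier work is that of Guerrieri, Ni and Weyman \cite{GNW1,GNW2,GNW3}, which builds on Weyman's generic rings for resolutions of length three \cite{Wey2}. To a perfect ideal of height three they attach a ``higher structure map'' on the same representation $V$. They show that two linked ideals can be read off from the two arms of the graph, and that a local ideal is licci exactly when this map is non-zero modulo the maximal ideal. These ideas, and the use of the graph (\ref{graph}) for licci ideals of arbitrary height, are theirs. See \cite{CGNW} for Gorenstein ideals of height four. The lack of higher structure maps in arbitrary codimension is pointed out in \cite{GNW3} as the obstacle to going further.

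Our construction does not use free resolutions. We compactify the iterated generic links of Huneke and Ulrich \cite{HU} to a tower of Grassmann bundles, and we build $w$ one floor at a time. We impose only the quadrics $Q$, rather than all equations of the highest weight orbit, and this makes each step a linear problem. A vanishing theorem (Section \ref{chains}) then gives both existence and uniqueness (Section \ref{structure}). The other main ingredient is a moving lemma (Section \ref{moving}), which turns a path in the flag variety into a sequence of actual links. Sections \ref{correspondence} and \ref{licci} contain the classification and its consequences. We note that $V$ usually has infinite dimension, and we do not claim an algorithm for deciding stable equivalence.

\tableofcontents

\section{Background from liaison theory and representation theory}\label{background}

\begin{notation}\label{setting}
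Throughout, $k$ is a field of characteristic zero and $c\ge 2$. The ring $R$ is of one of two kinds.
\begin{itemize}
\item[(P)] $R$ is the homogeneous coordinate ring of $\PP^n_k$, where $n\ge c$ and $k$ is algebraically closed. Ideals to be linked, their generators and all links are homogeneous.
\item[(L)] $R$ is a Gorenstein local ring containing $k$, of dimension at least $c$.
\end{itemize}
The unit ideal has infinite height. We call an ideal {\em unmixed} if all its associated primes have height $c$, so that the unit ideal is included. Two ideals $I,I'$ are {\em linked by} $\fc$ if $\fc$ has $c$ generators, $\hgt\fc\ge c$, $\fc:I=I'$ and $\fc:I'=I$.
\end{notation}

The complete intersections lie in one even liaison class, which is its own residual class \cite{Sch,Mig}. Our convention merely adds the unit ideal to it. Recall that an ideal $I\supset\fc$ is unmixed if and only if $\fc:(\fc:I)=I$.

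Let $A$ be a Cohen--Macaulay $k$-algebra, $F$ a finite-dimensional vector space, and $f\colon F\to A$ a linear map. Put $I=f(F)A$, and write $H^i(f)$ for the cohomology of the Koszul complex $(\ext^\bullet F^*\otimes A,\,f\wedge\cdot)$. If $\hgt I\ge c$, there is a natural isomorphism $H^c(f)\cong\Ext^c_A(A/I,A)$.

\begin{lemma}\label{koszul}
Let $e_1,\dots,e_c$ be part of a basis of $F$, and suppose that the ideal $\fc=(f(e_1),\dots,f(e_c))$ has height at least $c$. Then $H^i(f)=0$ for $i<c$, and evaluation at $e_1\wedge\dots\wedge e_c$ gives an isomorphism $H^c(f)\cong(\fc:I)/\fc$.
\end{lemma}

\begin{proof}
The Koszul complex on the first $c$ elements is a resolution of $A/\fc$, placed in degree $c$. Tensor it with the Koszul complex on the remaining elements.
\end{proof}

\subsection*{The representation}
Our reference for Kac--Moody theory is \cite{Kumar}. Fix a {\em format} $(d,t)$ with $d,t\ge1$. Let $\fg$ be the Kac--Moody algebra of the graph (\ref{graph}), with Chevalley generators $D_s^\pm$ and simple roots $\alpha_s$. Let $V$ be the irreducible module whose highest weight $\omega$ is the fundamental weight of $x_1$. Starting from a highest weight vector $e_1$, put
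\[
e_{l+1}=D^-_{x_l}e_l,\qquad a_i=D^-_{y_i}\cdots D^-_{y_1}e_c,\qquad b_j=D^-_{z_j}\cdots D^-_{z_1}e_c,
\]
\[
K=\langle e_1,\dots,e_c\rangle,\qquad F=K\oplus\langle a_1,\dots,a_d\rangle,\qquad F'=K\oplus\langle b_1,\dots,b_t\rangle .
\]
Let $H$ be the torus whose character group is freely generated by $\omega$ and the $\alpha_s$. It acts on $V$, and the weights of the $e_l,a_i,b_j$ form another basis of its character group.

The torus $H$ and the copies of $\SL_2$ for the nodes $s\ne z_1$ generate the group $L=\GL(F)\times\GL(T)$. Here $T$ has a basis $\tau_1,\dots,\tau_t$ with $\wt\tau_j=\wt b_j-\sum_l\wt e_l$. Grade $\fg$ and $V$ by the coefficient of $\alpha_{z_1}$. Then
\[
\fg_{-1}=\ext^{c-1}F\otimes T,\qquad \fg_1=(\ext^{c-1}F\otimes T)^*,
\]
and the top layer of $V$ is $F$. The next layer is a non-zero quotient of $\fg_{-1}\otimes F$. This tensor product has two irreducible summands, and the one generated by $D^-_{z_1}\otimes e_1$ maps to zero. So the first two layers of $V$ form the space
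\[
E=F\oplus(\ext^cF\otimes T),\qquad\text{with } b_j=e_1\wedge\dots\wedge e_c\otimes\tau_j .
\]
We write a linear map $E\to A$ as a pair $(f,\zeta)$, where $\zeta=(\zeta_1,\dots,\zeta_t)$ and $\zeta_j\in\ext^cF^*\otimes A$.

The parabolic group $P=L\ltimes\exp\prod_{i>0}\fg_i$ acts locally finitely on $V$. It acts on $E$ through $\bar P=L\ltimes\fg_1$, and $\fg_1$ acts by contraction. Thus, with a suitable normalization, $\nu\in\fg_1\otimes A$ changes $(f,\zeta)$ into $(f,\zeta+f\wedge\nu)$. Interchanging the $y$-arm and the $z$-arm gives $L',T',E',P',\bar P'$.

The components of $f\wedge\zeta$ span a $P$-submodule $Q(F)\cong\ext^{c+1}F\otimes T$ of $S^2E$. Its highest weight vector has weight $\wt a_1+\wt b_1$ and is killed by every $D_s^+$. The nodes $x_1,\dots,x_{c-1},y_1,z_1$ give a subalgebra $\mathfrak{so}_{2c+2}$, under which $e_1$ generates the vector representation. The highest weight vector lies in the symmetric square of this representation and has weight zero there, so it is the invariant quadric. This description is symmetric in the two arms. Hence $Q(F)$ and $Q(F')$ generate the same highest weight submodule $Q\subset S^2V$.

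\begin{definition}
A {\em Rao vector} over a $k$-algebra $A$ is a linear map $w\colon V\to A$ such that the induced map $S^2V\to A$ kills $Q$. We put
\[
\fc(w)=w(K)A,\qquad I(w)=w(F)A,\qquad I'(w)=w(F')A,\qquad \sigma(w)=w(V)A .
\]
A Rao vector over $R$, with $w|_E=(f,\zeta)$, {\em presents} the ideal $I$ if $I=I(w)$ is unmixed and the classes of $\zeta_1,\dots,\zeta_t$ generate $H^c(f)\cong\Ext^c_R(R/I,R)$.
\end{definition}

The equation $f\wedge\zeta=0$ gives $I(w)I'(w)\subset\fc(w)$ for every Rao vector. The simplest example is the covector $e_1^*$, which takes the value $1$ on $e_1$ and vanishes on the other weight spaces. It is a Rao vector because $2\omega$ is not a weight of $Q$.

\begin{lemma}\label{link}
Let $w$ be a Rao vector over $R$ with $\hgt\fc(w)\ge c$. The following are equivalent.
\begin{itemize}
\item[(a)] $w$ presents $I(w)$.
\item[(b)] $I(w)$ and $I'(w)$ are linked by $\fc(w)$.
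\item[(c)] With the two arms interchanged, $w$ presents $I'(w)$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{koszul}, the $\zeta_j$ generate $H^c(f)$ exactly when $I'(w)=\fc(w):I(w)$. In that case $I(w)$ is unmixed exactly when $I(w)=\fc(w):I'(w)$. So (a) is equivalent to (b), which is symmetric.
\end{proof}

\subsection*{Stable equivalence}
In case (P), a {\em grading} of $V$ is a homomorphism from the character group of $H$ to $\mathbb Z$. It amounts to an arbitrary choice of degrees for the $e_l,a_i,b_j$. A Rao vector over $R$ always comes with a grading, and it is required to preserve degrees. We call $l\in L(R)$ {\em homogeneous} if it takes the given bases of $F$ and $T$ to homogeneous bases of $F\otimes R$ and $T\otimes R$. The degrees of the new bases define a new grading, for which the composite $wl$ is a Rao vector. The same applies to $L'(R)$. In case (L), all references to degrees are to be ignored.

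An {\em admissible transformation} is a product $g=l_1\cdots l_m$ of elements of $L(R)$ and $L'(R)$, each homogeneous for the grading produced by the preceding ones. Let
\[
\cX=\{\,g(F\otimes R)\ :\ g\text{ admissible}\,\}.
\]
This is a set of $R$-valued points of the Kac--Moody flag variety of $P$. It depends only on $R$, the graph and the grading.

\begin{definition}\label{def-equiv}
Two Rao vectors $w,u$ of the same format are {\em equivalent} if $u=w\gamma$, where $\gamma$ is an $R$-linear automorphism of $V\otimes R$ that preserves $Q\otimes R$ and maps $\cX$ onto $\cX$. In case (P) the source and target carry the gradings of $u$ and $w$, and $\gamma$ must preserve degrees.
\end{definition}

For instance, $wg$ is equivalent to $w$ for every admissible $g$.

Suppose that $\tilde V$ and $\tilde Q$ belong to a larger format. Then $V$ is the sum of the weight spaces of $\tilde V$ that do not involve the new nodes, and $Q\subset\tilde Q$. So a Rao vector on $\tilde V$ has a {\em restriction} to $V$. The projection $\tilde V\to V$ commutes with $L$ and $L'$. It maps $\tilde Q$ to $Q$, because both are generated by the same vector under lowering operators. Composing a Rao vector on $V$ with this projection gives a {\em trivial extension}; the new basis vectors may be given any degrees. A trivial extension adds zeros to the lists $f$ and $\zeta$, so it does not change the ideal presented.

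\begin{definition}
Two Rao vectors are {\em stably equivalent} if they have trivial extensions that are equivalent.
\end{definition}

\begin{example}
Let $c=2$. The graph has type $A$, and $V=\ext^{t+1}(T^*\oplus F)\otimes\det T$. Generators of $\Ext^1_R(I,R)$ define an $N$-type resolution
\[
0\to T^*\otimes R\to N\to I\to0 ,
\]
in which $N$ has rank $t+1$ and is generated by $T^*\oplus F$. The resulting map $V\to(\ext^{t+1}N)^{**}\cong R$ is a Rao vector presenting $I$. Increasing $d$ adds a zero generator to $N$, and increasing $t$ adds a free summand. So in codimension two our invariant is the Pl\"ucker vector of Rao's.
\end{example}

\section{A vanishing theorem for chains of links}\label{chains}

Put $P''=P\cap P'$. Let $P_i=P$ for odd $i$ and $P_i=P'$ for even $i$, and define
\[
Z_N=P_1\times^{P''}P_2\times^{P''}\cdots\times^{P''}P_N/P'',\qquad Z_0=\text{a point}.
\]
A finite-dimensional $P''$-module gives a vector bundle on $Z_N$, which we denote by the corresponding script letter. We omit pull-backs from the notation. Let $(F_N,E_N,T_N)$ be $(F,E,T)$ for even $N$ and $(F',E',T')$ for odd $N$. Then $\cK\subset\cF_N\subset\cE_N$ are subbundles of $V\otimes\cO_{Z_N}$. For example, the fibre of $\cK$ at $[p_1,\dots,p_N]$ is $p_1\cdots p_NK$.

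For $N\ge1$, the projection $\pi\colon Z_N\to Z_{N-1}$ is the Grassmann bundle $\Gr(c,\cF_{N-1})$, with tautological subbundle $\cK$. On $Z_N$ we have
\begin{equation}\label{recursion}
\begin{gathered}
\cF_N/\cK=\det\cK\otimes\cT_{N-1},\qquad \cF_{N-1}/\cK=\det\cK\otimes\cT_N,\\
\cF_{N-1}+\cF_N\subset\cE_{N-1}\cap\cE_N .
\end{gathered}
\end{equation}
One should think of $Z_N$ as the space of chains of $N$ links, and of $\cF_N$ as the space of generators of the last ideal.

Let $V_N$ be the span of $P_1\cdots P_NK$, and let $Q_N\subset S^2V_{N+2}$ be the span of $P_1\cdots P_NQ(F_N)$. These spaces have finite dimension, and
\[
V_1=F,\qquad V_2=E,\qquad V=\bigcup V_N,\qquad Q=\sum Q_N .
\]

We need two facts about Bott--Samelson varieties. They are usually stated over $\mathbb C$, but everything is defined over $\mathbb Q$. We normalize the line bundle $\cO(\mu)$ of an integral weight $\mu$ so that dominant weights give globally generated bundles. As usual, $\rho$ takes the value $1$ on every simple coroot.

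\begin{theorem}[{Kumar, Mathieu; see \cite[\S\S8.1--8.2]{Kumar}, \cite{Mat}}]\label{KM}
Let $Y$ be the Bott--Samelson variety of a word in the simple reflections, not necessarily reduced. Let $\Delta_1+\dots+\Delta_r$ be its boundary, a divisor with simple normal crossings.
\begin{itemize}
\item[(a)] The canonical bundle of $Y$ is $\cO(-\rho)(-\sum\Delta_j)$.
\item[(b)] If $\mu$ is dominant and $V(\mu)$ is the irreducible module of highest weight $\mu$, then $V(\mu)^*\to H^0(Y,\cO(\mu))$ is surjective.
\end{itemize}
\end{theorem}

\begin{lemma}\label{BS}
\begin{itemize}
\item[(a)] $H^0(Z_N,\cF_N^*)=V_{N+1}^*$ and $H^0(Z_N,\cE_N^*)=V_{N+2}^*$.
\item[(b)] Let $M$ be an irreducible $P_{N+1}$-module of highest weight $\mu$. If $\mu+\rho$ is dominant, then $H^p(Z_N,\cM^*)=0$ for $p>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Concatenate reduced words for the longest elements in the Weyl groups of $P_1,\dots,P_{N+1}$. The resulting Bott--Samelson variety $Y$ maps to the bundle $\tilde Z\to Z_N$ whose fibre is the full flag variety of $P_{N+1}$. This map is a birational morphism of smooth varieties followed by a sequence of flag bundles, so pulling back along it does not change the cohomology of a line bundle. The Borel--Weil theorem on the fibres of $\tilde Z\to Z_N$ now gives
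\[
H^p(Z_N,\cM^*)=H^p(Y,\cO(\mu)).
\]

For $M=F_N$, Theorem \ref{KM}(b) says that $V^*\to H^0(Z_N,\cF_N^*)$ is onto. Its kernel is the annihilator of $V_{N+1}$, which proves the first part of (a). The case $N=1$, and its analogue with the arms interchanged, show that $\pi_*\cF_{N+1}^*=\cE_N^*$. This gives the second part.

The variety $Y$ is a tower of $\PP^1$-bundles whose sections give the $\Delta_j$. So there is an ample divisor $\sum m_j\Delta_j$ with all $m_j>0$. By Theorem \ref{KM}(a), the class of $\cO(\mu)$ is
\[
K_Y+\sum(1-\eta m_j)\Delta_j+\Big(\cO(\mu+\rho)+\eta\sum m_j\Delta_j\Big).
\]
For small rational $\eta>0$ the last term is ample, and (b) follows from the Kawamata--Viehweg vanishing theorem.
\end{proof}

On $Z_N$ put $\cA^i=(\ext^i\cF_N\otimes\cT_N)^*$. These bundles will be the terms of a Koszul complex. By (\ref{recursion}), the bundle $\ext^{c-1}\cK\otimes\cT_N=\cK^*\otimes\cF_{N-1}/\cK$ is the relative tangent bundle of $\pi$. So there is a natural surjection $\cA^{c-1}\to\Omega_\pi$.

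\begin{proposition}\label{vanishing}
Let $N\ge1$ and $p>0$.
\begin{itemize}
\item[(a)] If $0\le i<c-1$, then $R^p\pi_*\cA^i=0$ and $H^p(Z_N,\cA^i)=0$.
\item[(b)] The map $\cA^{c-1}\to\Omega_\pi$ induces isomorphisms on $R^p\pi_*$ and on $H^p$. In particular $R^1\pi_*\cA^{c-1}=\cO$, and $H^1(Z_N,\cA^{c-1})$ is the line spanned by the class $c_1(\cK)\in H^1(Z_N,\Omega_\pi)$.
\end{itemize}
\end{proposition}

\begin{proof}
By symmetry we may assume that $N$ is even, so that $P_N=P'$. Let $i\le c-1$. By (\ref{recursion}), the $P''$-module $\ext^iF\otimes T$ has a filtration, beginning with the submodule $M_0$, whose quotients are
\[
M_m=\ext^{i-m}K\otimes(\det K)^{m-1}\otimes F'/K\otimes\ext^mT',\qquad 0\le m\le \min(i,d).
\]
For $\GL(K)\times\GL(F'/K)$ the highest weight of $M_m$ is
\[
\big(m^{i-m},\,(m-1)^{c-i+m}\ \big|\ 1,0,\dots,0\big),
\]
where exponents denote repetition. We apply Bott's theorem \cite[\S4.1]{Wey1} to $\cM_m^*$ on the fibres $\Gr(c,F')$.

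Suppose $m=0$. One exchange turns the middle entries $(-1\,|\,1)$ into $(0\,|\,0)$. If $i<c-1$, the result contains the adjacent entries $(-1,0)$, so all direct images vanish. If $i=c-1$, then $\cM_0^*=\Omega_\pi$, whose only direct image is $R^1\pi_*\Omega_\pi=\cO\cdot c_1(\cK)$.

Suppose $m=1$. The middle entries are $(0\,|\,1)$, so all direct images vanish.

Suppose $m\ge2$. The weight is dominant for $\GL(F')$, so the higher direct images vanish. The bundle $\pi_*\cM_m^*$ is dual to that of the irreducible $P'$-module with highest weight
\[
\mu=\sum_{j\le m}\wt a_j+\wt b_1-\sum_{l>i-m}\wt e_l .
\]
This weight is non-negative on the coroots of $L'$. The only other simple coroot belongs to $y_1$. It takes the value $1$ on $e_c$ and $b_1$, the value $-1$ on $a_1$, and the value $0$ on the remaining $e_l$ and $a_j$. Its value on $\mu$ is therefore $-1+1-1=-1$. By Lemma \ref{BS}(b), $\pi_*\cM_m^*$ has no higher cohomology on $Z_{N-1}$.

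So the kernel of $\cA^i\to\cM_0^*$ has neither higher direct images nor higher cohomology, and both assertions follow.
\end{proof}

\section{Existence and uniqueness of Rao vectors}\label{structure}

In this section $A$ is any Cohen--Macaulay $k$-algebra, and $S_N=Z_N\times\Spec A$. The bundle $\cE_N$ has structure group $\bar P_{N+1}$.

\begin{definition}\label{def-sym}
A {\em symmetry} is an $A$-linear automorphism $\gamma$ of $V\otimes A$ with the following property. There are $A$-automorphisms $\phi_N$ of the $S_N$, compatible with the projections, such that $\gamma$ maps each $\cE_N$ onto $\phi_N^*\cE_N$ by an isomorphism of $\bar P_{N+1}$-bundles.
\end{definition}

When $A=R$ is as in case (P), a grading of $V$ gives an action of $\mathbb G_m$ on $S_N$ and on all our bundles. We then require $\gamma$ and the $\phi_N$ to be equivariant.

\begin{lemma}\label{sym-equiv}
If $\gamma$ is a symmetry over $R$, then $w\gamma$ is equivalent to $w$.
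\end{lemma}

\begin{proof}
The space $Q(F_N)$ is a $\bar P_{N+1}$-submodule of $S^2E_N$. Hence $\gamma$ permutes the fibres of the associated bundle, and it preserves their span $Q_N\otimes R$.

A (graded) direct summand of rank $c$ of $F\otimes R$ has the form $l(K\otimes R)$ for a homogeneous $l\in L(R)$, and similarly for $F'$. By induction, the (equivariant) sections of $S_N\to\Spec R$ are exactly the $[l_1,\dots,l_N]$ for which $l_1\cdots l_N$ is an admissible product of elements taken alternately from $L(R)$ and $L'(R)$. So $\cX$ is the set of fibres of the $\cF_N$, for even $N$, along these sections. The $\phi_N$ permute the sections.
\end{proof}

The next lemma produces symmetries. The idea that a one-dimensional $H^1$ makes a Bott--Samelson tower rigid appears in \cite{OSWW}.

\begin{lemma}\label{extend}
Let $\nu\in H^0(S_N,\cA^{c-1})$. There is a symmetry that is the identity on $V_{N+1}$ and on $S_0,\dots,S_N$, and that induces $1+\nu$ on $\cE_N$. In case (P) we assume that $\nu$ has degree zero.
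\end{lemma}

\begin{proof}
For $M\ge N$ we construct $\phi_M$, together with an isomorphism $\theta_M\colon\cE_M\to\phi_M^*\cE_M$ of $\bar P_{M+1}$-bundles. We start with $\phi_N=\mathrm{id}$ and $\theta_N=1+\nu$.

Suppose $\phi_M$ and $\theta_M$ are given. The scheme $S_{M+1}$, the subbundles $\cK\subset\cF_{M+1}\subset\cE_M$ on it, and the bundle $\cT_{M+1}$ are all constructed from the $\bar P_{M+1}$-bundle $\cE_M$. So $\theta_M$ induces an automorphism $\phi_{M+1}$ and a lift of it to $\cF_{M+1}$ and $\cT_{M+1}$.

The unipotent radical of $\bar P_{M+2}$ is a vector group, and its associated bundle is $\cA^{c-1}$. Hence the $\bar P_{M+2}$-bundles with the given $\cF_{M+1}$ and $\cT_{M+1}$ are classified by $H^1(S_{M+1},\cA^{c-1})$. By Proposition \ref{vanishing}(b) this group is $A\cdot c_1(\cK)$, so $\phi_{M+1}$ acts on it trivially. Therefore the lift extends to an isomorphism $\theta_{M+1}$. In case (P), the possible $\theta_{M+1}$ form a $\mathbb G_m$-stable affine subspace of a graded vector space, and we choose one of degree zero.

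By Lemma \ref{BS}(a), $\theta_M$ is induced by a unique automorphism of $V_{M+2}\otimes A$. These automorphisms are compatible, because $\theta_{M+1}$ and $\theta_M$ agree on $\cF_{M+1}$. Their union is the required symmetry. It fixes $V_{N+1}$ because $1+\nu$ fixes $\cF_N$.
\end{proof}

We can now prove the structure theorem.

\begin{theorem}\label{existence}
Let $(f,\zeta)\colon E\to A$ satisfy $\hgt f(F)A\ge c$ and $f\wedge\zeta=0$.
\begin{itemize}
\item[(a)] The pair $(f,\zeta)$ extends to a Rao vector.
\item[(b)] Let $w$ be such an extension. Let $u$ be a Rao vector with the same $f$, whose cocycles have the same classes in $H^c(f)$ as the $\zeta_j$. Then $u=w\gamma$ for a symmetry $\gamma$.
\end{itemize}
In case (P) both statements hold with all data homogeneous.
\end{theorem}

\begin{proof}
Let $N\ge1$, and suppose that $w\colon V_{N+1}\to A$ extends $(f,\zeta)$ and kills $Q_0,\dots,Q_{N-1}$. For $N=1$ this is our hypothesis. We study the extensions of $w$ to $V_{N+2}$ that kill $Q_N$. On $S_N$ the map $w$ is defined on $\cE_{N-1}$, hence on $\cF_{N-1}$ and $\cF_N$. Let $\fc\subset\cO_{S_N}$ be the image of $\cK$.
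\smallskip

{\em Claim 1}: The ideal sheaf $\fc$ has height at least $c$.
\smallskip

By induction, the zero locus of $w|\cF_{N-1}$ has codimension at least $c$ in $S_{N-1}$. Over its complement, $\fc$ defines the bundle of $c$-planes in the kernel of $w|\cF_{N-1}$, which has codimension $c$. This proves the claim. The induction continues because $\cK\subset\cF_N$.
\smallskip

Let $\cB$ be the image of the map $\cA^{c-1}\to\cA^c$ given by exterior multiplication with $w|\cF_N$. By Claim 1 and Lemma \ref{koszul}, the sequence
\[
0\to\cA^0\to\cA^1\to\dots\to\cA^{c-1}\to\cB\to0
\]
is exact on $S_N$. Proposition \ref{vanishing} now gives
\begin{equation}\label{cohB}
\begin{gathered}
H^0(S_N,\cA^{c-1})\twoheadrightarrow H^0(S_N,\cB),\qquad R^1\pi_*\cB=\cO_{S_{N-1}},\\
H^1(S_N,\cB)=H^0(S_{N-1},R^1\pi_*\cB)=A .
\end{gathered}
\end{equation}

Let $\cS$ be the sheaf of those maps $\psi\colon\cE_N\to\cO_{S_N}$ that agree with $w$ on $\cF_N$, agree with $w$ modulo $\fc$ on $\cF_{N-1}$, and kill the bundle of quadrics associated to $Q(F_N)$. By Lemma \ref{BS}(a), the global sections of $\cS$ are exactly the extensions that we seek.
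\smallskip

{\em Claim 2}: The sheaf $\cS$ is a torsor under $\cB$.
\smallskip

Assume by symmetry that $N$ is even, and trivialize the $P''$-bundle locally. To give $\psi$ is then to give $t$ Koszul cocycles of degree $c$ whose values at $e_1\wedge\dots\wedge e_c$ are congruent to $w(b_1),\dots,w(b_t)$ modulo $\fc$. Since $w$ kills $Q_{N-1}$, all products $w(a_i)w(b_j)$ lie in $\fc$. By Lemma \ref{koszul} such cocycles exist, and they are unique up to coboundaries.
\smallskip

{\em Claim 3}: The torsor $\cS$ is trivial.
\smallskip

By (\ref{cohB}) its class is an element $o\in A$. This element vanishes on every open set $U\subset S_{N-1}$ such that $\cS$ has a section over $\pi^{-1}U$. Take a point at which $w|\cF_{N-1}$ is surjective, and a small affine neighborhood $U$. Lift $U\to Z_{N-1}$ to an element $g$ of $P_1(U)\cdots P_{N-1}(U)$. The Koszul complex of $w|\cF_{N-1}$ is exact on $U$. So after multiplying $g$ by an element of $P_N(U)$ we may assume that $wg=e_1^*$ on $E_{N-1}$.

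Now $e_1^*g^{-1}$ is a Rao vector over $\cO(U)$, defined on all of $V$, and it agrees with $w$ on $\cE_{N-1}$. Its restriction to $\cE_N$ is a section of $\cS$ over $\pi^{-1}U$. Thus $o$ vanishes on a dense open subset of $S_{N-1}$. As $S_{N-1}$ is Cohen--Macaulay, $o=0$.
\smallskip

So $w$ extends to $V_{N+2}$. In case (P) the extensions form a $\mathbb G_m$-stable affine space, and we choose one of degree zero. Induction on $N$ proves (a).

For (b), suppose that $u$ and $w$ agree on $V_{N+1}$, as they do for $N=0$. Their restrictions to $\cE_N$ differ by $(w|\cF_N)\wedge\nu$ for some $\nu\in H^0(S_N,\cA^{c-1})$, of degree zero in case (P). For $N=0$ this is the hypothesis, and for $N\ge1$ it follows from Claim 2 and (\ref{cohB}). Let $\gamma_N$ be the symmetry given by Lemma \ref{extend}. Then $u$ and $w\gamma_N$ agree on $V_{N+2}$, and we continue with $w\gamma_N$ in place of $w$. On each $V_M$ and each $S_M$, almost all the $\gamma_N$ act trivially. So $\gamma=\gamma_0\gamma_1\gamma_2\cdots$ is a symmetry, and $u=w\gamma$.
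\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-structure}]
Define $f$ on $F$ by the given values. By Lemma \ref{koszul} there are cocycles $\zeta_j$, unique up to coboundaries, whose values at $e_1\wedge\dots\wedge e_c$ are congruent to the $h'_j$. Adding coboundaries makes these values equal to the $h'_j$. Now apply Theorem \ref{existence}.
\end{proof}

\begin{corollary}\label{well-defined}
Every unmixed ideal $I\subset R$ is presented by a Rao vector, and any two Rao vectors that present $I$ are stably equivalent.
\end{corollary}

\begin{proof}
For existence, choose generators of $I$ and of $\Ext^c_R(R/I,R)$ and apply Theorem \ref{existence}(a). Given two presentations, extend each one trivially by as many zero generators of both kinds as the other one has, in the same degrees. Elements of $L(R)$ then turn both lists of generators of $I$ into the union of the two lists, and do the same for $\Ext^c_R(R/I,R)$. Now apply Theorem \ref{existence}(b) and Lemma \ref{sym-equiv}.
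\end{proof}

\section{A moving lemma}\label{moving}

An admissible transformation $l_1\cdots l_m$ looks like a sequence of links, but the ideals $\fc(wl_1\cdots l_i)$ may have height less than $c$. In this section we show that the path can be moved, with its ends fixed, so that this does not happen. The reduction to rank two is modeled on an argument of M\"uhlherr and Ronan for twin buildings \cite{MR}.

Fix a Rao vector $w$ over $R$ with $\hgt\sigma(w)\ge c$. Let $\Omega$ be the set of all $wg$, with their gradings, where $g$ is admissible. Call $u\in\Omega$ {\em good} if
\[
\hgt\,(u(e_1),\dots,u(e_j))\ge j\qquad\text{for } j=1,\dots,c .
\]
If $\hgt I(u)\ge c$, then $ul$ is good for some homogeneous $l\in L(R)$. To see this, order the generators by decreasing degree and add to each a general combination of the later ones.

For a set $\Theta$ of one or two nodes, let $G_\Theta$ be the reductive group generated by $H$ and the corresponding copies of $\SL_2$. Let $B_\Theta$ be its standard Borel subgroup, and let $n_s\in G_s(k)$ represent the reflection at the node $s$. The {\em $s$-panel} of $u$ is the set of all $ug$ with $g\in G_s(R)$ homogeneous. A {\em gallery} is a finite sequence in $\Omega$ in which consecutive terms share a panel. The {\em $\Theta$-residue} of $u$ consists of the elements that can be reached from $u$ through $s$-panels with $s\in\Theta$. Invertible matrices over $R$ (homogeneous ones, in case (P)) are products of elementary, diagonal and permutation matrices. So any two elements of $\Omega$ are joined by a gallery.

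\begin{proposition}\label{move}
The set $\Omega$ contains a good element. Any two good elements are joined by a gallery of good elements.
\end{proposition}

We first need a measure of how far an element is from being good. The span of $G_{s_1}\cdots G_{s_j}e_1$ is stable under the Borel subgroup. Let $W_j$ be the sum of these spans over all words of length $j$. Then $W_j=\langle e_1,\dots,e_{j+1}\rangle$ for $j<c$, the union of the $W_j$ is $V$, and $W_{j+1}$ is spanned by the sets $G_sW_j$.

By a {\em family} we mean a linear map $u$ from $V$ to the functions on $\Lambda\times\Spec R$, where $\Lambda$ is a smooth irreducible variety. An element of $\Omega$ is a family for which $\Lambda$ is a point. For a point $\xi$ of $\Lambda\times\Spec R$, let $\lambda_u(\xi)$ be the least $j$ such that $u(W_j)$ does not vanish at $\xi$. The function $\lambda_u$ is upper semicontinuous. Composing $u$ with an element of $B_\Theta$ does not change it, and composing with an element of $G_s$ changes it by at most one.

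Let $\epsilon$ be a function from the primes of $R$ of height less than $c$ to the non-negative integers, non-decreasing with respect to inclusion. We call the family $u$ {\em $\epsilon$-bounded} if
\[
\lambda_u(\xi)\le\codim\xi+\epsilon(\fp)
\]
whenever $\xi$ lies over a prime $\fp$ of height less than $c$. An element of $\Omega$ is good exactly when it is $0$-bounded. Every $u\in\Omega$ is bounded by a constant function, because $u(W_j)$ generates $\sigma(w)$ for large $j$.

An {\em $s$-move} adds parameters to a family, as follows.
\begin{itemize}
\item In case (L), replace $u$ by $u\exp(\tau D_s^+)n_s$, with a new parameter $\tau\in\AAA^1$.
\item In case (P), call a grading {\em $s$-sorted} if $D_s^-$ does not raise degrees. If the grading of $u$ is not $s$-sorted, first replace $u$ by $un_s$. Then compose with a variable element of $\Gamma_s$, the connected algebraic group of degree-preserving elements of $G_s(R)$.
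\end{itemize}
In case (P) the group $\Gamma_s$ contains $\exp(pD_s^-)$ for all forms $p$ of a certain non-negative degree. So in both cases, over any prime of height less than $c$, the new parameters map smoothly to $G_s/B_s=\PP^1$.

\begin{lemma}\label{families}
\begin{itemize}
\item[(a)] A move of an $\epsilon$-bounded family is $\epsilon$-bounded.
\item[(b)] In case (P), the members of an $\epsilon$-bounded family are $\epsilon$-bounded for all parameters in a dense open subset of $\Lambda$.
\item[(c)] In case (L), let finitely many $\epsilon$-bounded families be defined on an open subset of $\AAA^m_R$ that meets the closed fibre. Then there is a Zariski dense set of points of $k^m$ at which all their members are defined and $\epsilon$-bounded.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Smooth maps preserve codimension, so we may work on the $\PP^1$ over a point $\xi$. At its generic point, $\lambda\le\lambda_u(\xi)$. At its other points, $\lambda\le\lambda_u(\xi)+1$ and the codimension is $\codim\xi+1$.

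(b) The closed sets $\{\lambda_u\ge j\}$ have only finitely many components in all. A general fibre of each component over $\Lambda$ is empty or has the same codimension as the component. Since $\epsilon$ is non-decreasing, the inequality at the generic point of the component gives the inequality on the fibre.

(c) Argue in the same way, specializing one variable at a time. For all but finitely many $a\in k$, the hyperplane $\tau_m=a$ contains none of the components and still meets the closed fibre of the open set.
\end{proof}

\begin{lemma}\label{rank2}
Two $\epsilon$-bounded elements $u,u'$ of the same $\Theta$-residue are joined by a gallery of $\epsilon$-bounded elements.
\end{lemma}

\begin{proof}
We treat the two cases separately.
\smallskip

{\em Case} (L). Write $u'=ug$ with $g\in G_\Theta(R)$. Make moves along a reduced word for the longest element of the Weyl group of $G_\Theta$. This gives families $uy(\tau)$ and $u'y(\tau')$, where $y$ identifies an affine space with the big cell of $G_\Theta/B_\Theta$. The equation $y(\tau)B_\Theta=gy(\tau')B_\Theta$ defines an isomorphism over $R$ between open subsets of the two parameter spaces, and these subsets meet the closed fibres. Use it to regard all the intermediate families as functions of $\tau$, and apply Lemma \ref{families}(c). We obtain $\epsilon$-bounded galleries from $u$ and from $u'$ whose ends differ by an element of $B_\Theta(R)$. This element is a product of elements of the groups $B_s(R)$, and these do not change $\lambda$.
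\smallskip

{\em Case} (P). The gradings that occur in the residue form an orbit of the finite Weyl group of $G_\Theta$. Exactly one of them is $s$-sorted for every $s\in\Theta$. The elements with this grading form a set $u_0\Gamma$, where $\Gamma$ is the algebraic group of degree-preserving elements of $G_\Theta(R)$. The group $\Gamma$ is generated by its connected subgroups $\Gamma_s$, $s\in\Theta$. Indeed, the only point to check is the non-simple root in type $A_2$, and its root subgroup is generated by commutators because $R_aR_b=R_{a+b}$ for $a,b\ge0$.

Starting from $u$, finitely many moves sort the grading. Further moves give a family whose parameter space dominates $\Gamma$. By Lemma \ref{families}(b), every point of a dense open subset of $u_0\Gamma$ is joined to $u$ by an $\epsilon$-bounded gallery. The same holds for $u'$, and the two open sets meet.
\end{proof}

\begin{proof}[Proof of Proposition \ref{move}]
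Suppose that $\epsilon'$ is obtained from $\epsilon$ by lowering the value at one prime $\fp_0$ by one, and that $\epsilon'$ is still non-negative and non-decreasing. Put $j=\hgt\fp_0+\epsilon'(\fp_0)$. Call a node $s$ a {\em descent} of $u$ if $u(G_sW_j)\not\subset\fp_0$. An $\epsilon$-bounded element has a descent, since $\lambda_u(\fp_0)\le j+1$.
\smallskip

{\em Claim 1}: If $s$ is a descent of an $\epsilon$-bounded element $u$, then the $s$-panel of $u$ contains an $\epsilon'$-bounded element.
\smallskip

The $s$-move of $u$ is $\epsilon$-bounded. Over $\fp_0$ it has $\lambda\le j$ at the generic point, and hence $\lambda\le j+1$ at all points. So it is $\epsilon'$-bounded, and Lemma \ref{families} applies.
\smallskip

{\em Claim 2}: If two good elements are joined by an $\epsilon$-bounded gallery $u_0,\dots,u_m$, then they are joined by an $\epsilon'$-bounded gallery.
\smallskip

Choose a descent $s_i$ of each $u_i$, and an $\epsilon'$-bounded element $u_i^+$ in the $s_i$-panel of $u_i$. We take $u_0^+=u_0$ and $u_m^+=u_m$. Suppose that $u_i$ and $u_{i+1}$ share an $r$-panel. Having $s_i$ as a descent is an open condition on the line $G_r/B_r$ over the residue field of $\fp_0$, and it holds at $u_i$. The same is true for $s_{i+1}$ and $u_{i+1}$. So a suitable member $v$ of the $r$-move of $u_i$ is $\epsilon$-bounded and has both descents. By Claim 1 there are $\epsilon'$-bounded elements $v'$ and $v''$ in the $s_i$-panel and the $s_{i+1}$-panel of $v$. In the sequence
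\[
u_i^+,\quad v',\quad v'',\quad u_{i+1}^+,
\]
consecutive terms lie in common residues, of types $\{s_i,r\}$, $\{s_i,s_{i+1}\}$ and $\{s_{i+1},r\}$. Lemma \ref{rank2} proves the claim.
\smallskip

It remains to lower a constant bound $q\ge1$ to $q-1$ in finitely many such steps. For $0\le h<c$ and a finite set $\Sigma$ of primes of height $h$, let $\epsilon_{h,\Sigma}$ take the value $q$ on $\Sigma$ and on the primes of height greater than $h$, and the value $q-1$ elsewhere. The constant $q$ is $\epsilon_{0,\Sigma}$, where $\Sigma$ is the set of minimal primes. The two claims let us remove the primes of $\Sigma$ one at a time.

If $h<c-1$, an $\epsilon_{h,\emptyset}$-bounded element $u$ is $\epsilon_{h+1,\Sigma}$-bounded for some finite $\Sigma$. Indeed, a prime of height $h+1$ at which $\lambda_u=h+1+q$ is minimal over $u(W_{h+q})$. The same then holds for a gallery, since it is finite. Continuing in this way we reach $\epsilon_{c-1,\emptyset}$, which is the constant $q-1$.
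\end{proof}

\section{The Rao correspondence}\label{correspondence}

The following theorem contains Theorem \ref{intro-main}.

\begin{theorem}\label{main}
Let $R$ be as in Notation \ref{setting}, and let $w$ and $u$ be Rao vectors presenting the unmixed ideals $I$ and $J$. The following are equivalent.
\begin{itemize}
\item[(a)] $I$ and $J$ are evenly linked.
\item[(b)] $w$ and $u$ are stably equivalent.
\item[(c)] $J=I(\tilde wg)$ for a trivial extension $\tilde w$ of $w$ and an admissible $g$.
\end{itemize}
Moreover, whenever $I(\tilde wg)$ has height at least $c$, it is unmixed, it is presented by $\tilde wg$, and it is evenly linked to $I$.
\end{theorem}

\begin{proof}
We begin with the last statement, which also shows that (c) implies (a). We may assume that $\tilde w=w$. Composing with elements of $L(R)$ changes neither the ideals nor the property of presenting them, so we may assume that $w$ and $wg$ are good. By Proposition \ref{move} they are joined by a gallery of good elements $w=w_0,\dots,w_m=wg$.

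Suppose that $w_i$ presents $I(w_i)$, and that $w_i$ and $w_{i+1}$ share an $s$-panel. If $s\ne z_1$, then $G_s\subset L$, so $w_{i+1}$ presents the same ideal. If $s=z_1$, then $G_s\subset L'$, so $I'(w_{i+1})=I'(w_i)$ and condition (c) of Lemma \ref{link} is preserved. By that lemma $w_{i+1}$ presents $I(w_{i+1})$, and both $I(w_i)$ and $I(w_{i+1})$ are linked to $I'(w_i)$. The statement follows by induction.

That (b) implies (c) is immediate from Definition \ref{def-equiv}, since $\gamma(F\otimes R)\in\cX$.

Finally, assume (a), and let $I=I_0,I_1,\dots,I_{2m}=J$ be a sequence of links. Extend $w$ trivially by $c$ zero generators, in the degrees of the first complete intersection. An element of $L(R)$ turns these into generators of that complete intersection and moves them to the positions $e_1,\dots,e_c$. By Lemma \ref{link}, the new vector presents $I_1$ with the arms interchanged. Repeat this with $L'(R)$ for the second link, and so on. Trivial extension commutes with admissible transformations, so all the extensions can be made at the start. We obtain a vector $\tilde wg$ that presents $J$. By Corollary \ref{well-defined} it is stably equivalent to $u$, and hence so is $w$.
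\end{proof}

Rao's theorem also says that every vector bundle of the appropriate kind comes from a liaison class. To state the analogue, call a Rao vector {\em proper} if $\hgt\sigma(w)>c$. Let $\approx$ be the equivalence relation on proper Rao vectors that is generated by equivalence and by restriction to a smaller format, whenever the restriction is proper. Write $I^{\mathrm{un}}$ for the intersection of the primary components of height $c$ of an ideal $I$ of height at least $c$. An unmixed ideal is {\em generically licci} if it is licci at each of its minimal primes.

\begin{theorem}\label{bijection}
Let $w$ be a proper Rao vector. There are admissible $g$ with $\hgt I(wg)\ge c$, and the corresponding ideals $I(wg)^{\mathrm{un}}$ lie in a single even liaison class $\cL(w)$. The map $w\mapsto\cL(w)$ induces a bijection
\[
\{\text{proper Rao vectors}\}/\!\approx\ \ \longleftrightarrow\ \ \{\text{even liaison classes of generically licci ideals}\}.
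\]
\end{theorem}

\begin{proof}
Good elements $u=wg$ exist by Proposition \ref{move}. Let $\fp$ be a minimal prime of $\fc(u)$. Then $\sigma(u)_\fp=R_\fp$. The translates of $F$ span $V$, so some admissible transform of $u$ presents the unit ideal of $R_\fp$. By Theorem \ref{main}, applied to $R_\fp$, the vector $u$ presents $I(u)_\fp$, and this ideal is licci. Lemma \ref{link} now shows that $I(u)^{\mathrm{un}}$ and $I'(u)^{\mathrm{un}}$ are linked by $\fc(u)$, since this can be checked at the primes $\fp$. Following a gallery of good elements as in the last proof, we see that $\cL(w)$ is well defined. It consists of generically licci ideals.

Equivalent vectors give the same set of ideals $I(wg)$, and hence the same class. Suppose that $\tilde w$ restricts to a proper vector $w$. We may assume that $w$ is good. Then
\[
I(w)\subset I(\tilde w)\subset\fc(w):I'(w)=I(w)^{\mathrm{un}},
\]
so $\cL(\tilde w)=\cL(w)$. Thus the map is defined on $\approx$-classes.

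Let $w$ present a generically licci ideal $I$. At each minimal prime $\fp$ of $I$, the unit ideal is in the class of $I_\fp$, so $\sigma(w)_\fp=R_\fp$ by Theorem \ref{main}(c). Hence $w$ is proper, and the map is surjective.

For injectivity, let $w$ be proper and good, with $w|_E=(f,\zeta)$. Enlarge $f$ to a system of generators of $I=I(w)^{\mathrm{un}}$. Enlarge the list of classes of the $\zeta_j$ to a system of generators of $\Ext^c_R(R/I(w),R)=\Ext^c_R(R/I,R)$. Theorem \ref{existence}(a) gives a vector that presents $I$ with these generators. Its restriction to the original format is equivalent to $w$ by Theorem \ref{existence}(b). So every $\approx$-class contains a vector that presents an ideal, and Theorem \ref{main} completes the proof.
\end{proof}

\section{Licci subschemes}\label{licci}

If $w$ presents $I$, put $\sigma(I)=\sigma(w)$. This is well defined by Corollary \ref{well-defined}. The next theorem contains Corollary \ref{intro-licci}. For perfect ideals of height three, the local criterion in (b) is due to Guerrieri, Ni and Weyman \cite{GNW2}.

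\begin{theorem}\label{thm-licci}
Let $I\subset R$ be unmixed.
\begin{itemize}
\item[(a)] The ideal $\sigma(I)$ depends only on the liaison class of $I$, and it contains every member of the class. In case (L) it is the sum of the members.
\item[(b)] For a prime $\fp\supset I$, the ideal $I_\fp$ is licci if and only if $\sigma(I)\not\subset\fp$.
\item[(c)] The ideal $I$ is licci if and only if $\sigma(I)=R$.
\end{itemize}
\end{theorem}

In case (P) we have to produce homogeneous links. For this we use permutation matrices, which are homogeneous for every grading.

\begin{lemma}\label{extremal}
Let $k$ be algebraically closed, and let $w\ne0$ be a Rao vector over $k$. Then $w(nK)\ne0$ for some product $n$ of permutation matrices from $L$ and $L'$.
\end{lemma}

\begin{proof}
Order the weights $\omega-\sum m_s\alpha_s$ lexicographically by the vectors $(m_s)$, and let $\mu$ be the first weight on which $w$ is non-zero. The component of $w$ of weight $\mu$ is again a Rao vector, because it agrees with $w$ on the quadrics of weight $2\mu$. Each $nK$ is a sum of weight spaces, so we may replace $w$ by this component. Then
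\[
U_N(w)=\{z\in Z_N:\ w(\cK_z)\ne0\}
\]
is stable under $H$. The $H$-fixed points of $Z_N$ are finite in number and are given by permutation matrices. The Euler characteristic of an $H$-stable open subset is the number of its fixed points \cite{BB}. So it suffices to show that $\chi(U_N(w))\neq0$ for some $N$.

Some translate of $w$ restricts to $e_1^*$ on $F$. By Theorem \ref{existence}(b) over the ring $k$, we have $w=e_1^*\gamma g$, where $\gamma$ is a symmetry and $g=l_1\cdots l_M$ represents a point $z\in Z_M$ with $M$ even. Let $g'$ represent $\phi_M(z)$. The fibres of $Z_{M+N}\to Z_M$ over $z$ and $\phi_M(z)$ are copies of $Z_N$, and $\phi_{M+N}$ gives an isomorphism $U_N(w)\cong U_N(e_1^*g')$.

By the Birkhoff decomposition \cite[\S6.2]{Kumar}, $e_1^*g'=e_1^*nb$, where $n$ represents an element of the Weyl group and $b$ is in the Borel subgroup. Since $b$ acts on $Z_N$, we get $U_N(w)\cong U_N(e_1^*n)$. The latter set is $H$-stable, and for large $N$ it contains a fixed point, given by $n^{-1}$. So its Euler characteristic is positive.
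\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-licci}]
(a) Stable equivalence and the interchange of the arms preserve $\sigma(w)$. So the first statement follows from Theorem \ref{main} and Lemma \ref{link}. In case (L), take $w$ good and make moves along a word $s_1,\dots,s_j$. By Lemma \ref{families}, the resulting vectors $wy(\tau)$ are good for a dense set of $\tau\in k^j$. For these $\tau$, the element $w(y(\tau)e_1)$ lies in a member of the class. The vectors $y(\tau)e_1$ span the same space as $G_{s_1}\cdots G_{s_j}e_1$, and these spaces exhaust $V$.

(c) If $I$ is licci, then the unit ideal is in its class, and $\sigma(I)=R$ by (a). In case (L) the converse also follows from (a). In case (P), suppose that $\sigma(I)=R$, and apply Lemma \ref{extremal} to the reduction of $w$ modulo the irrelevant ideal. We obtain an admissible $n$ with $I(wn)=R$. By Theorem \ref{main}, $I$ is licci.

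(b) The vector $w$ also presents $I_\fp$. Apply (c) to $R_\fp$.
\end{proof}

\begin{remark}
Parts (b) and (c) show that a subscheme is licci as soon as its cone is licci at the vertex. In the terminology of \cite{HMNU}, licci homogeneous ideals are homogeneously licci in the setting (P). This is consistent with the examples of \cite{HMNU,MN2}, because the moves of Section \ref{moving} often raise degrees.
\end{remark}

\begin{example}
Let $I$ be a perfect Gorenstein ideal of height three with $2r+1\ge5$ generators. Take $t=1$. The graph has type $D$, and $V$ is the half-spin representation $F\oplus\ext^3F\oplus\dots\oplus\ext^{2r+1}F$. The Pfaffians of all even orders of the Buchsbaum--Eisenbud matrix \cite{BE} form a pure spinor, and hence a Rao vector. Its coordinates on $F$ generate $I$. Its coordinates on $\ext^3F$ are the Pfaffians that generate the links of $I$ in \cite[Lemma 6.4]{MN2}, so it presents $I$. Its last coordinate is the empty Pfaffian, which is $1$. Thus Theorem \ref{thm-licci} recovers Watanabe's theorem \cite{Wat} that $I$ is licci.
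\end{example}

\begin{example}
The invariant can determine the subscheme itself. Suppose that $I_X$ is generated in degrees between $a$ and $b$, that the canonical module of $R/I_X$ vanishes in degrees below $-e$, and that
\[
ca>b+e+n+1 .
\]
The basis of $T$ then has degrees at least $-e-n-1$, so $\fg_{-1}=\ext^{c-1}F\otimes T$ raises degrees by more than $b-a$. All coordinates of $w$ outside $F$ therefore have degree greater than $b$. Hence $I_X$ is generated by the forms of degree at most $b$ in $\sigma(I_X)$. For instance, two rational normal curves in $\PP^n$, $n\ge5$, are in the same liaison class only if they are equal. For Cohen--Macaulay ideals, results of this kind go back to \cite{HU,PU}.
\end{example}

A given sequence of links restricts to a general linear subspace. The correspondence lets us treat special subspaces too.

\begin{corollary}
Let $X,Y\subset\PP^n$ be evenly linked, and let $\Pi$ be a linear subspace of dimension at least $c$ that meets both properly. Assume that $X$ is licci at the generic points of $X\cap\Pi$; this holds, for example, if $X$ is smooth. Then the top-dimensional parts of $X\cap\Pi$ and $Y\cap\Pi$ are evenly linked in $\Pi$.
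\end{corollary}

\begin{proof}
By Theorem \ref{main} we can write $I_Y=I(wg)$, where $w$ presents $I_X$ and $g$ is admissible. Reduce $w$ and $g$ modulo the ideal of $\Pi$. The reduction of $w$ is proper by Theorem \ref{thm-licci}(b), so Theorem \ref{bijection} applies.
\end{proof}

We close with two questions that our methods leave open.

\begin{question}
Does Theorem \ref{main} hold in positive characteristic? If one does not distinguish even from odd liaison, can the condition on $\cX$ be dropped from Definition \ref{def-equiv}?
\end{question}

\end{document}
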